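\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ox}{\otimes}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\sch}{\mathsf{s}}

\title{A Reconstruction Theorem for Nuclear and Trace Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
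A trace ideal in a symmetric monoidal category assigns a scalar to each closed diagram of its morphisms. We determine when such a system of scalars comes from contracting rapidly decreasing tensors on super Hilbert spaces. The criterion is nuclearity in Grothendieck's sense: the pairing obtained by cutting diagrams along $N$ wires must be $p$-nuclear for every $p>0$, with bounds exponential in $N$. A single $p<1/3$ already yields trace class operators, whereas $p=1$ does not. One further inequality, of Fredholm's type, characterizes realizability on ordinary Hilbert spaces.

This is an infinite-dimensional counterpart of Deligne's theorem on tensor categories of moderate growth. It assumes no duals, no abelian structure, no involution and no positivity.

As applications, we obtain a representation theorem for abstract trace ideals, an intrinsic description of the diagram integrals of smooth kernels, and a reconstruction of functorial field theories from their partition functions which does not require unitarity.
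\end{abstract}

\section{Introduction}

This paper is about the passage from traces back to operators. Abramsky, Blute and Panangaden \cite{ABP} introduced \emph{nuclear ideals} and \emph{trace ideals} to single out, in a monoidal category without duals, the morphisms that can still be handled like matrices. Among their models were the Hilbert--Schmidt operators, the trace class operators, and the integral operators with smooth kernels. They also proposed that a conformal field theory in the sense of Segal \cite{Segal} is a functor to Hilbert spaces respecting such ideals; see \cite{BPP} for this idea, and \cite{HT} for a recent construction of functorial theories from conformal nets. The axioms leave a basic question open. When is an abstract trace ideal really an ideal of matrices?

The question has a concrete form. Morphisms in a trace ideal can be wired together into closed diagrams, and each closed diagram has a scalar value. We call the resulting function a \emph{partition function}. For a category of bordisms it is the partition function of physics. We ask which functions on closed diagrams are obtained by contracting tensors.

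In finite dimensions there is a well developed theory. Doplicher and Roberts \cite{DR} represented symmetric tensor $C^*$-categories with conjugates on finite-dimensional Hilbert spaces. Deligne \cite{Deligne} removed positivity. He proved that a rigid abelian symmetric tensor category over $\CC$ has a fibre functor to super vector spaces exactly when the lengths of tensor powers grow at most exponentially, or equivalently when each object is killed by a Schur functor. In combinatorics the same question is studied through the \emph{connection matrices} of Freedman, Lov\'asz and Schrijver \cite{FLS}. Szegedy \cite{Szegedy} treated the positive case, Schrijver \cite{Schrijver} characterized finite-dimensional tensors by the vanishing of an antisymmetrizer, and Regts and Sevenster \cite{RS} related exponentially bounded rank to super tensors. All of this concerns objects that have duals, and so excludes the situations for which nuclear ideals were designed.

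In infinite dimensions, the closest result is due to McNamara and Wang \cite{MW}. They reconstruct a unitary field theory from a partition function that is finite, real, continuous, multiplicative and reflection positive, by a reduction to the theorem of Doplicher and Roberts. Positivity is what supplies their Hilbert spaces. It is not available for a non-unitary theory, for a general family of integral kernels, or for a trace ideal in a category without an involution. We know of no earlier reconstruction theorem covering these cases.

We prove one here. Deligne's growth condition bounds a rank exponentially. We replace the rank by its natural substitute in infinite dimensions, Grothendieck's $p$-nuclear quasi-norm \cite{Grothendieck}. A partition function is called \emph{nuclear} if, for every $p>0$, its connection matrices are $p$-nuclear with bounds exponential in the number of legs. The main result, Theorem~\ref{main}, says that this is necessary and sufficient for realization by rapidly decreasing tensors on super Hilbert spaces. The tensors can be chosen to satisfy every linear relation that the partition function satisfies, so that they define a functor.

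The proof first converts nuclearity into estimates for Young idempotents, which take the place of the vanishing of a Schur functor. We then adjoin vectors and covectors to the category. Adjoining generic vectors is Deligne's idea. Here it is carried out in commutative Banach algebras, and Gelfand theory allows us to repeat it indefinitely with no loss in the estimates. Finally we resolve the identity wire in terms of the adjoined vectors. For this we use the maximal volume method of matrix approximation \cite{GT}, together with an inequality for Schur functions that plays the part of Lidskii's theorem.

Our theorem does not contain that of \cite{MW}. We obtain neither a unitary structure nor uniqueness of the realization, and we make no claim of novelty in the case of finite rank.

\section{Categorical Preliminaries}

We use the graphical language of symmetric monoidal categories. Since identities need not have traces, every wire in a closed diagram will begin and end at a box.

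\subsection{Diagrams}

\begin{defn}
A \emph{signature} $\Sigma$ consists of a set of \emph{sorts} and a set of \emph{boxes}. Each box has a finite list of inputs and a finite list of outputs, and each of these has a sort. A \emph{diagram} is a finite family of boxes, with repetitions allowed, together with a sort-preserving bijection between some of their outputs and some of their inputs. The matched pairs are its \emph{wires}. The unmatched inputs and outputs are its \emph{legs}, and they are numbered. The \emph{type} of a diagram records the sort and direction of each leg. A diagram without legs is \emph{closed}. Isomorphic diagrams are identified.
\end{defn}

A \emph{context} $k$ for a type is a prescription for closing the diagrams $g$ of that type. Each leg of $g$ is joined either to another leg of $g$ or to a leg of a fixed auxiliary diagram, all of whose legs are used. The resulting closed diagram is written $k[g]$. If $g$ has one input and one output, of the same sort, then $\tr g$ denotes the closed diagram obtained by joining them.

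\begin{defn}
A \emph{partition function} is a complex function $Z$ on closed diagrams with $Z(\emptyset)=1$ and $Z(D\sqcup D')=Z(D)Z(D')$. We extend it linearly. A linear combination $c$ of diagrams of one type is \emph{negligible} if $Z(k[c])=0$ for every context $k$.
\end{defn}

A \emph{weight} assigns a positive number $|f|$ to each box. The weight $|g|$ of a diagram, or $|k|$ of a context, is the product of the weights of its boxes.

\subsection{Realizations}

Suppose that each sort $a$ is given a super Hilbert space $H_a$, with a finite or countable homogeneous orthonormal basis $v_1,v_2,\dots$. Suppose that each box $f$ is given an even tensor $T_f$, whose entries $T_f(\mathbf{i})$ have one index for each input and output. We call these data \emph{summable} if there are a weight and summable sequences $\tau_a\geq0$ such that
\[
|T_f(\mathbf{i})|\leq |f|\prod_{j}\tau_{a_j}(i_j),
\]
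where $a_j$ is the sort of the $j$th index. We call them \emph{smooth} if one can take $\tau_a(i)=O(i^{-r})$ for all $r$.

After changing the weight we may assume that $\sum_i\tau_a(i)\leq1$. Any diagram $g$ then has an absolutely convergent contraction $T_g$, formed with the Koszul sign rule. Each wire contributes at most $\sum_i\tau_a(i)^2\leq 1$, so
\begin{equation}\label{entry}
|T_g(\mathbf{i})|\leq |g|\prod_{\text{legs }j}\tau_{a_j}(i_j).
\end{equation}
In particular $T_g$ is a trace class operator, and $T_{\tr g}$ is its supertrace when $\tr g$ is defined.

\begin{defn}
Summable data form a \emph{realization} of $Z$ if $T_D=Z(D)$ for all closed $D$. The realization is \emph{exact} if $T_c=0$ for every negligible $c$. It is \emph{even} if each $H_a$ has zero odd part.
\end{defn}

In any realization, $T_c=0$ implies that $c$ is negligible. An exact realization therefore satisfies precisely the linear relations that $Z$ does.

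\begin{rem}\label{countable}
For a countable signature, smoothness just means that each $T_f$ is rapidly decreasing. Indeed, let $t_f(n)$ be the largest modulus of an entry of $T_f$ having some index at least $n$. If $T_f$ has $q\geq1$ indices, then $|T_f(\mathbf{i})|\leq\prod_jt_f(i_j)^{1/q}$. The countably many rapidly decreasing sequences $t_f^{1/q}$ are each dominated by a multiple of a single one, namely their sum with sufficiently small positive coefficients.
\end{rem}

\section{Nuclearity}

For each type, the numbers $Z(k[g])$ form a matrix whose rows are diagrams and whose columns are contexts. This is the \emph{connection matrix} of that type. After division by $|g||k|$ we regard it as a map from $\ell^1$ to $\ell^\infty$, and apply Grothendieck's definition.

\begin{defn}\label{nuclear}
Let $0<p\leq1$. A partition function $Z$ is \emph{$p$-nuclear} for a given weight if there are constants $K(a)\geq1$, one for each sort, with the following property. For every type there is an expansion
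\[
Z(k[g])=|g|\,|k|\sum_i s_i\,\alpha_i(g)\,\beta_i(k),
\qquad
\sum_i s_i^{\,p}\leq\prod_{\text{legs }j}K(a_j),
\]
in which $s_i\geq0$ and the functions $\alpha_i,\beta_i$ are bounded by $1$. We say that $Z$ is \emph{nuclear} if there is one weight for which it is $p$-nuclear for all $p\in(0,1]$.
\end{defn}

The type with no legs gives $|Z(D)|\leq|D|$. No relation is assumed between the expansions for different types. The content of the theorem below is that they can all be replaced by tensor products of one expansion for each sort.

A \emph{cable} in a diagram $g$ is a finite set $W$ of wires of a single sort. For $\gamma\in\Sym(W)$, the diagram $g^\gamma$ is obtained by joining the source of each $x\in W$ to the target of $\gamma(x)$. Disjoint cables can be rewired simultaneously.

\begin{defn}
We say that $Z$ satisfies \emph{Fredholm's inequality} if, for some weight, every closed diagram $D$ with disjoint cables $W_1,\dots,W_l$ has
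\[
\Big|\sum_{\gamma\in\Sym(W_1)\times\dots\times\Sym(W_l)}\sgn(\gamma)\,Z(D^\gamma)\Big|\leq|D|.
\]
\end{defn}

Both conditions persist when the weight is increased, so we may use a common weight for them.

\begin{thm}\label{main}
Let $Z$ be a partition function on any signature.
\begin{enumerate}
\item If $Z$ is $p$-nuclear for some $p<1/3$, then it has an exact summable realization.
\item $Z$ has a smooth realization if and only if it is nuclear.
\item $Z$ has an even smooth realization if and only if it is nuclear and satisfies Fredholm's inequality.
\end{enumerate}
In the last two statements the realization can be chosen to be exact.
\end{thm}

We prove necessity now. Sufficiency occupies Sections~\ref{young} to~\ref{recon}.

\begin{proof}[Proof of necessity]
Take a smooth realization with $\sum_i\tau_a(i)\leq1$. We have
\[
Z(k[g])=\sum_{\mathbf{i}}\pm\, T_g(\mathbf{i})\,T_k(\mathbf{i}),
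\]
where the sign depends only on $\mathbf{i}$. The tensor $T_k$ is the contraction of the auxiliary diagram of $k$, multiplied by Kronecker symbols, so $|T_k(\mathbf{i})|\leq|k|$. By \eqref{entry}, this is an expansion of the required form with $s_{\mathbf{i}}=\prod_j\tau_{a_j}(i_j)$. We may take $K(a)=\max(1,\sum_i\tau_a(i)^p)$, which is finite for every $p>0$.

If the realization is even, the operator $\sum_\gamma\sgn(\gamma)\gamma$ on a tensor power of $H_a$ has entries $0$ and $\pm1$. The alternating sum in Fredholm's inequality is then bounded by the product, over the boxes of $D$, of $\sum_{\mathbf{i}}|T_f(\mathbf{i})|\leq|f|$.
\end{proof}

\begin{expl}\label{dust}
The first statement of the theorem fails for $p=1$. Take one sort, and one box $f$ of weight $1$ with one input and one output. Put $Z(\tr f)=1$ and $Z(\tr f^n)=0$ for $n\geq2$. This is the regular character of the infinite symmetric group, familiar from Thoma's classification \cite{Thoma}.

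After zero and repeated rows and columns are deleted, the connection matrix with $N$ inputs and $N$ outputs is the identity matrix of size $N!$. This is the average of the matrices $\epsilon\ox\epsilon$ over all sign vectors $\epsilon$, so $Z$ is $1$-nuclear. It also satisfies Fredholm's inequality, since at most one term of the sum is nonzero.

In a summable realization, the even and odd blocks $X_0,X_1$ of $T_f$ would satisfy $\det(1-zX_0)=e^{-z}\det(1-zX_1)$. They would have the same nonzero eigenvalues, and hence the same trace by Lidskii's theorem \cite{Simon}. This contradicts $Z(\tr f)=1$.
\end{expl}

\begin{rem}
A matrix of rank $\rho$ with entries bounded by $1$ has an expansion with $\rho$ terms and all $s_i\leq2$, by Lemma~\ref{cross} below. So if $|Z(D)|\leq|D|$ and the ranks of the connection matrices are exponentially bounded, then $Z$ is nuclear. In this sense nuclearity extends the finite-dimensional growth condition.
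\end{rem}

\section{Young Idempotents}\label{young}

Nuclearity is not a linear condition on $Z$. In this section we extract from it a family of linear inequalities. Our reference for symmetric functions is \cite{Macdonald}.

\subsection{Systems of bounds}

For a partition $\lambda$ of $m$, let $\chi_\lambda$ be the corresponding irreducible character of $S_m$ and $d_\lambda$ its degree. The central idempotent
\[
P_\lambda=\frac{d_\lambda}{m!}\sum_{\gamma\in S_m}\chi_\lambda(\gamma)\,\gamma
\]
can be \emph{inserted} on a cable of $m$ wires, giving a linear combination of rewirings. The moduli of its coefficients sum to at most $d_\lambda$, because $\chi_\lambda$ has mean square $1$.

\begin{defn}
Fix a weight. A \emph{system of bounds} $\cB$ assigns to each sort $a$ a set $\cB_a$ of pairs $(\lambda,B)$, with $\lambda$ a partition and $B>0$.

A \emph{cabled diagram} is a diagram $g$ with disjoint cables $W_1,\dots,W_l$, where $l\geq0$, each carrying a pair $(\lambda_j,B_j)$ from the set for its sort, with $|\lambda_j|=|W_j|$. It stands for the linear combination obtained by inserting $P_{\lambda_j}$ on $W_j$ for all $j$. Its \emph{size} is $|g|\prod_jB_j$. We say that $Z$ \emph{obeys} $\cB$ if its modulus on each closed cabled diagram is at most the size.

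The system has \emph{order} $r$ if for each $a$ there is a $K$ such that $(\lambda,K^{|\lambda|}d_\lambda^{-r})\in\cB_a$ for all $\lambda$. It is \emph{even} if $((1^m),(m!)^{-1/2})\in\cB_a$ for all $a$ and $m$.
\end{defn}

\begin{prop}\label{bounds}
If $Z$ is $p$-nuclear, it obeys a system of order $1/p-1$. If $Z$ is nuclear, it obeys a single system which has every order $r=1,2,\dots$. If it also satisfies Fredholm's inequality, this system can be taken even.
\end{prop}

\begin{proof}
Let $D$ be closed, with disjoint cables $W_j$ of sorts $a_j$. Put $\Gamma=\prod_j\Sym(W_j)$ and $F(\gamma)=Z(D^\gamma)/|D|$. Cut all the wires in the cables. If we renumber the output legs by $\gamma$, and close the result by the box-free context corresponding to $\delta$, we obtain $D^{\delta\gamma}$. Thus $F(\delta\gamma)$ is a submatrix of a normalized connection matrix.

Give $\Gamma$ its uniform probability measure. By Definition~\ref{nuclear}, the integral operator on $L^2(\Gamma)$ with kernel $F(\delta\gamma)$ is a sum of rank one operators of norms at most $s_i$, where
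\[
\sum_is_i^{\,p}\leq\kappa:=\prod_jK(a_j)^{2|W_j|}.
\]
For $p\leq1$ the $p$th power of the Schatten quasi-norm is subadditive \cite{McCarthy}. So the $p$th powers of the singular values of this operator sum to at most $\kappa$.

Let $\rho$ be the irreducible representation of $\Gamma$ given by partitions $\lambda_j$, of dimension $d=\prod_jd_{\lambda_j}$, and let $\hat F$ be the average of $F(\gamma)\rho(\gamma)$. Each singular value of $\hat F$ occurs $d$ times among those of our operator. Hence $d\,\|\hat F\|_p^p\leq\kappa$. The value of $Z$ on $D$ with the $P_{\lambda_j}$ inserted is $|D|\,d\operatorname{Tr}\hat F$, and $|\operatorname{Tr}\hat F|\leq\|\hat F\|_1\leq\|\hat F\|_p$. This value is therefore at most $|D|\,\kappa^{1/p}d^{\,1-1/p}$ in modulus, which proves the first statement.

Now let $Z$ be nuclear. For each $s>0$, the first statement gives bounds $L_s(a)^{|\lambda|}d_\lambda^{-s}$, with $L_s(a)\geq1$. We must allow different cables to use different exponents. Divide the cables into classes $J_0,J_1,J_2,\dots$. The class $J_0$ is to be empty unless Fredholm's inequality holds, and its cables carry antisymmetrizers. Let $z$ be the value of $Z$ on $D$ with all the idempotents inserted, divided by $|D|$. Put $s(r)=2^{r+1}(r+1)$. Expanding the idempotents outside one class gives
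\begin{align*}
|z|&\leq\prod_{j\in J_r}L_{s(r)}(a_j)^{|\lambda_j|}d_{\lambda_j}^{-s(r)}\prod_{j\notin J_r}d_{\lambda_j}\qquad(r\geq1),\\
|z|&\leq\prod_{j\in J_0}\frac1{|W_j|!}\prod_{j\notin J_0}d_{\lambda_j}.
\end{align*}
Take the geometric mean of these inequalities, giving the one for $J_r$ the exponent $2^{-r-1}$. A cable in $J_r$ with $r\geq1$ then contributes at most $L_{s(r)}(a_j)^{|\lambda_j|}d_{\lambda_j}^{-r}$. A cable in $J_0$ has $d_{\lambda_j}=1$ and contributes $(|W_j|!)^{-1/2}$.
\end{proof}

\subsection{An inequality of Lidskii type}

Given complex numbers $\pp_1,\pp_2,\dots$, regard them as values of the power sums. Write $\hh_n$, $\ee_n$ and $\sch_\lambda$ for the resulting values of the complete, elementary and Schur functions. The next lemma bounds a trace in terms of a spectral radius.

\begin{lem}\label{lidskii}
Let $r>0$. Suppose that $\limsup|\hh_n|^{1/n}\leq\eta$ and $\limsup|\ee_n|^{1/n}\leq\eta$, and that $d_\lambda|\sch_\lambda|\leq A^{|\lambda|}d_\lambda^{-r}$ for all $\lambda$. Then $|\pp_1|^{r+1}\leq A\eta^r$.
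\end{lem}

\begin{proof}
Fix $\theta>\eta$, and choose $C\geq1$ with $|\hh_n|,|\ee_n|\leq C\theta^n$ for all $n$. In Frobenius notation, the Schur function of a hook is $\sch_{(a|b)}=\sum_{j=0}^b(-1)^j\hh_{a+1+j}\ee_{b-j}$. Its modulus is at most $(b+1)C^2\theta^{a+b+1}$. For $|\lambda|=N$, Giambelli's formula writes $\sch_\lambda$ as a determinant of hook functions, of size $\delta\leq\sqrt N$, in which each term has total degree $N$. Therefore
\[
|\sch_\lambda|\leq\delta!\,(NC^2)^\delta\,\theta^N=e^{o(N)}\theta^N,
\]
uniformly in $\lambda$. Combining this with the other hypothesis gives
\[
(d_\lambda|\sch_\lambda|)^{r+1}\leq A^Nd_\lambda^{-r}\big(d_\lambda\, e^{o(N)}\theta^N\big)^r=e^{o(N)}(A\theta^r)^N.
\]
Now $\pp_1^N=\sum_{|\lambda|=N}d_\lambda\sch_\lambda$, and this sum has $e^{o(N)}$ terms. Take $N$th roots, let $N\to\infty$, and then let $\theta$ decrease to $\eta$.
\end{proof}

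\section{Adjoining Points}\label{points}

From now on $Z$ obeys a fixed system of bounds $\cB$. The signature may contain no diagram with a single leg, so at first there is nothing from which to build a state space. We shall enlarge it by \emph{points}. A point is a box of weight $1$ with exactly one leg.

\subsection{Signs and norms}

Each point is declared to be even or odd, and the original boxes are even. A diagram now comes with a linear order on its odd boxes. Exchanging two boxes in this order multiplies the diagram by $-1$. In a disjoint union or a composite, the orders are concatenated from left to right. Joining legs and rewiring introduce no sign.

The closed diagrams span a supercommutative algebra under disjoint union. A partition function now means a unital homomorphism from this algebra to $\CC$. It vanishes on odd elements, since they square to zero.

For a linear combination $x$ of diagrams of one type, put
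\[
\|x\|=\inf\Big\{\sum_j|c_j|\operatorname{size}(g_j)\ :\ x=\sum_jc_jg_j,\ \ g_j\text{ cabled diagrams}\Big\}.
\]
An \emph{element} of that type is a member of the completion for this seminorm. We shall use three immediate consequences of the definition.
\begin{itemize}
\item Disjoint union and the joining of legs are contractive.
\item If we join $m$ pairs of legs of sort $a$, and insert $P_\lambda$ on the resulting cable, where $(\lambda,B)\in\cB_a$, then the norm is multiplied by at most $B$.
\item A partition function obeys $\cB$ if and only if it is bounded by the norm on closed elements.
\end{itemize}
An element is a \emph{vector} if its only leg is an output, and a \emph{covector} if its only leg is an input. It is \emph{homogeneous} if it is even or odd.

\begin{defn}
An \emph{extension} of $(\Sigma,Z)$ is a pair $(\Sigma',Z')$ with the following properties. The signature $\Sigma'$ is obtained from $\Sigma$ by adding points. The partition function $Z'$ obeys $\cB$ and restricts to $Z$. Every linear combination that is negligible for $Z$ is negligible for $Z'$.
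\end{defn}

An extension of an extension is an extension. So is the union of a chain of extensions, because each condition involves only finitely many boxes at a time.

\subsection{One step}

Here $\Sigma$ may already contain points. Let $g$ be a homogeneous element with $q\geq1$ legs and $\|g\|\leq1$. Form $\Sigma'$ by adding points $z_1,\dots,z_q$, where the leg of $z_i$ has the sort and direction of the $i$th leg of $g$. Their parities may be chosen freely, provided that they add up to the parity of $g$.

We define a linear functional $\psi$ on closed diagrams $D$ over $\Sigma'$. If the $z_i$ do not all occur equally often in $D$, put $\psi(D)=0$. Otherwise suppose that each occurs $n$ times, and number the copies of each $z_i$ from $1$ to $n$. At the cost of a sign, arrange the boxes in the order
\[
(\text{boxes of }\Sigma)\,(z_1\cdots z_q)^{(1)}\cdots(z_1\cdots z_q)^{(n)}.
\]
Replace each of the $n$ blocks by a copy of $g$, and apply $Z$. Then $\psi(D)$ is the average of the results over the $(n!)^q$ numberings.

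\begin{lem}\label{step}
The functional $\psi$ is bounded by the norm. For every even closed element $t$ over $\Sigma'$, there is an extension $(\Sigma',Z')$ with
\[
|Z'(t)|\geq\limsup_{n\to\infty}|\psi(t^n)|^{1/n}.
\]
\end{lem}

\begin{proof}
Every wire of $D$ remains a wire after the substitution, and substitution commutes with rewiring. Cables inside the copies of $g$ are disjoint from the cables of $D$. Since $\|g\|\leq1$ and points have weight $1$, substitution takes a closed cabled diagram to an element whose norm is at most the size of that diagram. Hence $|\psi(x)|\leq\|x\|$.

Let $R$ be the commutative Banach algebra of even closed elements over $\Sigma'$, and put
\[
J=\{x\in R:\psi(xy)=0\text{ for all }y\in R\}.
\]
This is a closed ideal, and it is proper because $\psi(1)=1$. The functional $\psi$ descends to $R/J$ with norm at most $1$. So the spectral radius of $t$ in $R/J$ is at least $\limsup|\psi(t^n)|^{1/n}$. By Gelfand theory, some character $Z'$ of $R/J$ attains this spectral radius. Characters are contractive, so $Z'$ obeys $\cB$.

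Set $Z'=0$ on odd closed diagrams. The result is still multiplicative, because a product of two odd diagrams has square zero.

If $D$ is even, closed, and over $\Sigma$, then $\psi(Dy)=Z(D)\psi(y)$ for all $y$. Thus $D-Z(D)\in J$, and $Z'$ restricts to $Z$. Finally, let $c$ be negligible for $Z$ and let $k$ be a context over $\Sigma'$. We may assume that $c$ is homogeneous and $k[c]$ is even. For every $y\in R$, the number $\psi(k[c]\,y)$ is a limit of linear combinations of numbers $Z(k'[c])$, with $k'$ a context over $\Sigma$. It is therefore zero. So $k[c]\in J$, and $Z'(k[c])=0$.
\end{proof}

The new function obeys the same bounds as the old one. This is what permits iteration.

\subsection{Saturation}

For a covector $w$ and a vector $u$ of the same sort, write $\ip wu=Z(wu)$. For a homogeneous vector or covector $\alpha$, let $\|\alpha\|_*$ be the supremum of the moduli of its pairings with homogeneous elements of norm at most $1$.

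An \emph{operator} of sort $a$ is an even element with one input and one output of that sort. For an operator $x$, define $\hh_n(x)$, $\ee_n(x)$ and $\sch_\lambda(x)$ from the power sums $\pp_n(x)=Z(\tr x^n)$. By multiplicativity and the Frobenius formula,
\begin{equation}\label{frob}
Z\big(\tr (P_\lambda\, x^{\ox N})\big)=d_\lambda\,\sch_\lambda(x)\qquad(|\lambda|=N),
\end{equation}
where $\tr$ joins each output to the corresponding input. We measure the distance from an operator $b$ to the identity wire by
\[
\eta(b)=\sup\big|\ip wu-\ip w{bu}\big|,
\]
taken over homogeneous $u$ and $w$ of norm at most $1$.

\begin{prop}\label{saturate}
After passing to an extension, we may assume the following.
\begin{enumerate}
\item[\rm(S1)] Let $g$ be homogeneous, and let $g(\alpha_1,\dots,\alpha_q)$ be the result of closing its legs with homogeneous vectors and covectors $\alpha_i$. Then
\[
|Z(g(\alpha_1,\dots,\alpha_q))|\leq\|g\|\prod_i\|\alpha_i\|_*.
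\]
\item[\rm(S2)] Let $y$ and $b$ be operators of one sort, and let $x=y-by$. Then both $\limsup|\hh_n(x)|^{1/n}$ and $\limsup|\ee_n(x)|^{1/n}$ are at most $\|y\|\,\eta(b)$.
\end{enumerate}
\end{prop}

\begin{proof}
By scaling, it is enough to treat $\|g\|<1$ and $\|y\|<1$, and to prove the inequalities without the factors $\|g\|$ and $\|y\|$. We first show how to secure one instance.

For (S1), we may assume that $q\geq1$, and that the parities of the $\alpha_i$ add up to that of $g$, since otherwise the left side is zero. Apply Lemma~\ref{step} to $g$, giving $z_i$ the parity of $\alpha_i$. Let $t$ be the disjoint union of the $q$ closed elements obtained by joining $\alpha_i$ to $z_i$. Each of these is even. Hence all numberings contribute equally to $\psi(t^n)$, and
\[
\psi(t^n)=\pm Z(g(\alpha_1,\dots,\alpha_q))^n.
\]
In the resulting extension,
\[
\prod_i\|\alpha_i\|_*\geq|Z'(t)|\geq|Z(g(\alpha_1,\dots,\alpha_q))|.
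\]

For (S2), apply the lemma to $y$. This adjoins a vector $u$ and a covector $w$ of a common parity $\varepsilon\in\{0,1\}$. Take $t=wu-wbu$. A numbering for $t^n$ determines a permutation $\pi$, which matches the copies of $u$ with the copies of $w$. Substitution produces one closed loop for each cycle of $\pi$, so
\[
\psi(t^n)=\pm\frac1{n!}\sum_{\pi\in S_n}\sgn(\pi)^\varepsilon\prod_{\text{cycles }C\text{ of }\pi}\pp_{|C|}(x).
\]
This is $\pm\hh_n(x)$ if $\varepsilon=0$ and $\pm\ee_n(x)$ if $\varepsilon=1$. In the resulting extension $\eta(b)\geq|Z'(t)|$. We apply the lemma once for each parity.

An instance, once secured, remains true in all further extensions. Its left side does not change, and the points that witness it are still present. Well-order the instances over the current signature and treat them in turn, taking unions at limit stages. Repeat this procedure $\omega_1$ times. Every element over the final signature is an absolutely convergent series of cabled diagrams. If its norm is less than $1$, the series can be chosen with total size less than $1$. Such a series involves only countably many points. So every instance over the final signature already occurs at an earlier stage, and has been treated.
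\end{proof}

\section{Reconstruction}\label{recon}

In this section $Z$ obeys $\cB$ and satisfies (S1) and (S2). We fix a sort $a$. Whenever $r>2$ is an order of $\cB$, we write $K$ for the corresponding constant. None of the choices made below depends on $r$.

\subsection{Maximal volume}

We recall the following standard method of approximating a matrix \cite{GT}.

\begin{lem}\label{cross}
Let $\beta$ be a bounded function on a product of sets $X\times Y$. Let $V_m$ be the supremum of the moduli of its $m\times m$ minors, with $V_0=1$. If $V_m>0$, there are $u_1,\dots,u_m\in Y$ and functions $\ell_1,\dots,\ell_m$ on $Y$, each a linear combination of rows of $\beta$, such that $|\ell_j|\leq2$ and
\[
\Big|\beta(w,u)-\sum_j\beta(w,u_j)\,\ell_j(u)\Big|\leq2V_{m+1}/V_m.
\]
\end{lem}

\begin{proof}
Choose $G=(\beta(w_i,u_j))$ with $|\det G|\geq V_m/2$, and put $\ell_j(u)=\sum_i(G^{-1})_{ji}\beta(w_i,u)$. By Cramer's rule, $\ell_j(u)$ is a minor of size $m$ divided by $\det G$. The error is a Schur complement, so it is a minor of size $m+1$ divided by $\det G$.
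\end{proof}

We apply this to the pairing of covectors with vectors. Elements of opposite parity pair to zero, so the two parities can be treated separately.

\begin{lem}\label{minors}
Let $u_1,\dots,u_m$ be vectors and $w_1,\dots,w_m$ covectors, all of one parity and of norm at most $1$. Then $G=(\ip{w_i}{u_j})$ satisfies $|\det G|\leq(Km^{-r})^m$. If $\cB$ is even, the pairing of odd elements vanishes.
\end{lem}

\begin{proof}
Suppose first that the parity is even. Take the disjoint union of $n$ copies of each $w_iu_i$, and insert $P_\lambda$ on the $mn$ connecting wires, where $\lambda$ is the rectangle with $m$ rows of length $n$. The value of $Z$ on the result is the diagonal entry of $P_\lambda G^{\ox mn}$ at the basis vector $v=v_1^{\ox n}\ox\dots\ox v_m^{\ox n}$ of $(\CC^m)^{\ox mn}$.

By Schur--Weyl duality, $G^{\ox mn}$ acts as $(\det G)^n$ on the range of $P_\lambda$. The orbit of $v$ is a basis of a permutation module of dimension $(mn)!/n!^m\leq m^{mn}$, which contains the irreducible $\lambda$ exactly once. Since $P_\lambda$ is central, its diagonal entries in this basis are equal, and so each is at least $d_\lambda m^{-mn}$. Therefore
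\[
|\det G|^n\,d_\lambda\, m^{-mn}\leq K^{mn}d_\lambda^{-r}.
\]
The hook formula gives $d_\lambda=(mn)!\prod_{i=0}^{m-1}i!/(n+i)!$, so $d_\lambda^{1/n}\to m^m$ as $n\to\infty$. The estimate follows on taking $n$th roots.

For odd elements, rewiring by $\gamma$ contributes the additional factor $\sgn(\gamma)$. We use the transposed rectangle, whose character is $\sgn\cdot\chi_\lambda$, and the calculation is the same.

Finally, if $u$ and $w$ are odd, then inserting the antisymmetrizer in $n$ copies of $wu$ gives the value $\ip wu^n$. If $\cB$ is even and the norms are at most $1$, this is bounded by $(n!)^{-1/2}$ for all $n$. Hence $\ip wu=0$.
\end{proof}

Fix $M\geq1$ and a parity. Let $V_m$ refer to the pairing between the unit balls of that parity. Among the $m<M$ with $V_m>0$, choose one that minimizes $V_{m+1}/V_m$. The minimum is at most $KM^{-r}$, since otherwise $V_M>(KM^{-r})^M$, contrary to Lemma~\ref{minors}. Apply Lemma~\ref{cross} with this $m$. The functions $\ell_j$ are given by covectors. Adding the results for the two parities, we obtain an operator
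\begin{equation}\label{bM}
b_M=\sum_ju_j\ell_j,\qquad\|u_j\|\leq1,\quad\|\ell_j\|_*\leq2,\quad\eta(b_M)\leq2KM^{-r}.
\end{equation}
There are fewer than $M$ terms of each parity. In particular $b_1=0$.

\subsection{Resolving a wire}

The operators $b_M$ approximate the identity between a vector and a covector. We need them to do so inside a loop as well. This is the step that would fail in Example~\ref{dust}.

\begin{lem}\label{loop}
For every operator $y$ of sort $a$, we have $Z(\tr(b_My))\to Z(\tr y)$ as $M\to\infty$.
\end{lem}

\begin{proof}
Put $x=y-b_My=y-\sum_ju_j(\ell_jy)$. Expand the left side of \eqref{frob} multilinearly. A term in which $q$ of the $N$ factors have the form $u_j(\ell_jy)$ equals $\pm Z(g(\ell_{j_1},\dots,\ell_{j_q}))$. Here $g$ is built from $N$ copies of $y$, from $q$ of the vectors $u_j$, and from one cable carrying $P_\lambda$. So $\|g\|\leq\|y\|^NK^Nd_\lambda^{-r}$. By (S1) and \eqref{bM}, the term is at most $2^q\|g\|$ in modulus. Summing gives
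\[
d_\lambda|\sch_\lambda(x)|\leq\big((1+4M)K\|y\|\big)^Nd_\lambda^{-r}.
\]
By (S2), the other hypothesis of Lemma~\ref{lidskii} holds with $\eta=2KM^{-r}\|y\|$. We conclude that
\[
|Z(\tr x)|^{r+1}\leq(1+4M)K\|y\|\,\big(2KM^{-r}\|y\|\big)^r.
\]
The right side tends to zero, because $r>1$.
\end{proof}

Call a vector or covector \emph{null} if it pairs to zero with everything. Any closed expression containing a null element has value zero, because the rest of the expression is an element with one leg. So we may work modulo null elements. By linear algebra, a finite sum $b$ of products $uw$ is then determined by its kernel $\ip{w'}{bu'}$.

\begin{lem}\label{series}
There is a finite or countable sequence of pairs $u^{(i)},w^{(i)}$, consisting of a vector and a covector of equal parity, with the following properties. Each $b_{2^k}$ is a partial sum of $\sum_iu^{(i)}w^{(i)}$, and
\[
\|u^{(i)}\|_*=\|w^{(i)}\|_*=O(i^{-r/2}).
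\]
If $\cB$ is even, all these elements are even.
\end{lem}

\begin{proof}
For $k\geq1$, consider the kernel of $b_{2^k}-b_{2^{k-1}}$ on the unit balls of one parity. Its rank is less than $2^{k+1}$, and by \eqref{bM} it is bounded by $4K2^{-(k-1)r}$. Apply Lemma~\ref{cross} with $m$ equal to the rank, so that the error is zero. This writes the kernel as a sum of fewer than $2^{k+1}$ products $uw$, each with
\[
\|u\|_*\|w\|_*\leq8K2^{-(k-1)r}.
\]
Discard the products with a null factor, and rescale the others so that $\|u\|_*=\|w\|_*$. List them in order of increasing $k$. A term arising at level $k$ has index $i<2^{k+3}$, which gives the estimate. The last assertion follows from Lemma~\ref{minors}.
\end{proof}

\subsection{The realization}

\begin{thm}\label{reconstruct}
Let $Z$ be a partition function obeying a system of bounds $\cB$ which has an order greater than $2$. Then $Z$ has an exact realization such that $\tau_a(i)=O(i^{-r/2})$ for every order $r>2$ of $\cB$. If $\cB$ is even, so is the realization.
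\end{thm}

\begin{proof}
Pass to the extension of Proposition~\ref{saturate}, and apply Lemma~\ref{series} to each sort $a$. Let $H_a$ have an orthonormal basis $(v_i)$, with $v_i$ of the same parity as $u^{(i)}$. Let $(v_i^*)$ be the dual basis, so that $v_i^*v_j=\delta_{ij}$ and $\sum_iv_iv_i^*$ is the identity. Put $\tau_a(i)=\|u^{(i)}\|_*$. This is summable since $r>2$.

Let $f$ be a box of the original signature. We define $T_f$ by the following rule. Closing the outputs of $T_f$ with covectors $v_i^*$, and its inputs with vectors $v_j$, is to give the value that $Z$ assigns to $f$ closed with the corresponding $w^{(i)}$ and $u^{(j)}$, taken in the same order. Reordering changes both sides by the same sign, so the rule is consistent. The tensor $T_f$ is even, because $Z$ vanishes on odd elements. By (S1),
\[
|T_f(\mathbf{i})|\leq|f|\prod_j\tau_{a_j}(i_j).
\]

Now let $g$ be any diagram over the original signature. Close its legs, if it has any, with some of the $w^{(i)}$ and $u^{(j)}$, and call the result $D$. Let $N$ be the number of wires of $g$. Cutting one of them leaves an operator, if $D$ is even, and Lemma~\ref{loop} allows us to replace that wire by $b_{2^k}$ in the limit $k\to\infty$. Treating the wires one after another, we find
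\[
Z(D)=\lim_{k_1\to\infty}\cdots\lim_{k_N\to\infty}Z\big(D\text{ with }b_{2^{k_j}}\text{ in the }j\text{th wire, for all }j\big).
\]
If $D$ is odd, both sides are zero.

Expand each $b_{2^{k_j}}$ as in Lemma~\ref{series}. In every term, each wire has been replaced by a product $u^{(i)}w^{(i)}$, so the term is a disjoint union of single boxes with all their legs closed. Both $Z$ and the contraction of tensors are multiplicative, and they follow the same sign rule. Hence the term equals the corresponding term in the contraction of the tensors $T_f$, where the wire is replaced by $v_iv_i^*$. That contraction converges absolutely, so the iterated limit is its sum. We have shown that $Z(D)$ is the value of $T_g$ closed with the corresponding $v_i^*$ and $v_j$.

For closed $g$, this says that $T_g=Z(g)$. If $c$ is negligible for the original partition function, then it is negligible in the extension, and so every entry of $T_c$ vanishes. Thus the realization is exact. The final assertion comes from Lemma~\ref{series}.
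\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Necessity was proved in Section~3. For sufficiency, combine Proposition~\ref{bounds} with Theorem~\ref{reconstruct}. In the first statement, the condition $p<1/3$ says exactly that $1/p-1>2$.
\end{proof}

The proof also shows that $Z$ is nuclear if and only if it obeys a system of bounds having every positive integer order. We thus have three equivalent conditions, as in Deligne's theorem: a growth condition, a condition on Schur functors, and the existence of a realization.

\section{Trace Ideals}

\subsection{A representation theorem}

Let $\cC$ be a strict symmetric monoidal category whose objects are the words in a set of sorts. Let $\cI$ be a two-sided ideal of morphisms, closed under $\ox$. Suppose that its endomorphisms carry a trace with values in $\operatorname{Hom}(I,I)$, satisfying the sliding, vanishing and tensor axioms for a trace ideal in \cite{ABP}.

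Regard every morphism of $\cI$ as a box. A nonempty closed diagram with boxes $f_1,\dots,f_n$ determines a symmetry $\sigma$, and hence a scalar $\tr(\sigma\circ(f_1\ox\dots\ox f_n))$. By sliding, this does not depend on the order of the boxes. We also assume the yanking axiom, in the following form. If the outputs of a box $f$ are joined in order to the inputs of a box $g$, then replacing the two boxes by $g\circ f$ does not change the scalar. This holds for trace class operators, for smooth kernels, and for bordisms, where the trace is given by gluing.

Let $\zeta\colon\operatorname{Hom}(I,I)\to(\CC,\times)$ be a homomorphism of monoids. Applying it to these scalars gives a partition function $Z_\zeta$, by the tensor axiom.

\begin{cor}\label{functor}
Suppose that $Z_\zeta$ is $p$-nuclear for some $p<1/3$. Then there are super Hilbert spaces $H_a$, and even trace class operators $F(f)$ between their tensor products for $f\in\cI$, such that:
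\begin{enumerate}
\item $F$ preserves composition and tensor products in $\cI$, and composition with symmetries;
\item the supertrace of $F(f)$ is $\zeta(\tr f)$ for each endomorphism $f\in\cI$;
\item $F(f)=F(g)$ if and only if $f-g$ is negligible.
\end{enumerate}
There is a smooth $F$ with these properties if and only if $Z_\zeta$ is nuclear. There is a smooth one on ordinary Hilbert spaces if and only if $Z_\zeta$ also satisfies Fredholm's inequality.
\end{cor}

\begin{proof}
Take an exact realization and put $F(f)=T_f$. The difference between the box $g\circ f$ and the corresponding diagram of two boxes is negligible, by yanking. The analogous differences for $f\ox g$ and for composites with symmetries are negligible, by the definition of $Z_\zeta$ and sliding. Exactness gives the first and third properties. The second is the value of the realization on $\tr f$. Conversely, any smooth $F$ with the first two properties is a smooth realization of $Z_\zeta$, and Theorem~\ref{main} applies.
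\end{proof}

\subsection{Traces in $\mathbf{DRel}$}

In the category $\mathbf{DRel}$ of \cite{ABP}, the objects are open subsets of Euclidean spaces, and the nuclear morphisms are the smooth kernels of compact support. A closed diagram of such kernels is evaluated by multiplying them and integrating over one variable for each wire. We can now say which systems of integrals arise.

\begin{cor}
A partition function on a countable signature is given by nuclear morphisms of $\mathbf{DRel}$ if and only if it is nuclear and satisfies Fredholm's inequality.
\end{cor}

\begin{proof}
A smooth kernel of compact support has rapidly decreasing coefficients in the basis of Hermite functions, and integration becomes contraction. By Remark~\ref{countable} we obtain an even smooth realization.

Conversely, take an even smooth realization. Choose disjoint intervals of lengths $i^{-2}$ inside a bounded subset of $\mathbb{R}$. Let $\phi_i$ be a real test function of $L^2$ norm $1$ supported in the $i$th interval, obtained by rescaling one fixed function. The $\phi_i$ are orthonormal, and their $k$th derivatives are $O(i^{2k+1})$. So the kernels
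\[
\sum_{\mathbf{i}}T_f(\mathbf{i})\prod_j\phi_{i_j}(x_j)
\]
are smooth and compactly supported, and their diagram integrals are the numbers $T_D$.
\end{proof}

\subsection{Field theories}

Let $\cC$ be a category of geometric bordisms, with connected boundaries as sorts. Let $\cI$ consist of the bordisms that have positive thickness everywhere, with the trace given by gluing the two ends. Then $\zeta$ is a multiplicative function of closed manifolds. The connection matrix records the values of $\zeta$ on the manifolds obtained by completing a piece with a prescribed boundary.

Corollary~\ref{functor} says that if these matrices are nuclear, then $\zeta$ is the partition function of a functorial field theory by trace class operators. No reality or positivity of $\zeta$ is needed.

The smoothness condition is a natural one here. Suppose that a theory has countably many sorts, that its cylinders act by trace class semigroups $e^{-tL}$ with $L$ self-adjoint, and that every bordism in $\cI$ factors through a cylinder at each boundary component. In an eigenbasis of $L$, ordered by increasing eigenvalues $E_i$, each sequence $e^{-E_i/n}$ is rapidly decreasing. As in Remark~\ref{countable}, one rapidly decreasing sequence dominates them all up to constants. So the theory is a smooth realization, and its partition function is nuclear.

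\section{Conclusions}

Nuclear ideals were abstracted from Grothendieck's nuclear maps. We have shown that his notion, applied to connection matrices, is also what decides whether an abstract trace ideal can be represented by smooth kernels. The spaces and their tensor factorization are recovered from the scalars alone.

Several questions remain. The first statement of Theorem~\ref{main} holds for $p<1/3$ and fails for $p=1$, and we do not know the exact threshold. At $p=1$, Example~\ref{dust} suggests that one should look for a classification in the manner of Thoma, with additional parameters for the mass that escapes to infinity.

Our construction involves many choices. In finite dimensions, the fibre functor is unique up to isomorphism and its automorphisms recover the category. It would be desirable to find a notion of minimal realization for which the same holds here.

Finally, Corollary~\ref{functor} represents the ideal $\cI$ and the symmetries, but not the other morphisms of $\cC$. Further estimates will be needed to decide when these can also be made to act by bounded operators.

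\end{document}
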